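\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Res}{Res}

\title[Class sizes and character degrees over a local ring]{Class sizes and character degrees of $\GL_n$\\ over a local principal ideal ring}
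\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite field $\mathbb F_q$, every $\ell\ge4$ and all sufficiently large $n$, the groups $\GL_n$ over $\mathbb F_q[t]/(t^\ell)$ and over the Witt vectors of length $\ell$ are shown to have different class equations and non-isomorphic complex group algebras. This disproves a conjecture of Onn. More generally, a compact discrete valuation ring is determined by the sizes of the similarity classes over its finite quotients, and also by the character degrees of their general linear groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Consider two finite commutative local principal ideal rings $A$ and $B$, with the same length $\ell$ and the same residue field $\kk$, of cardinality $q$ and characteristic $p$. The standard pair consists of $\kk[t]/(t^\ell)$ and the ring of truncated Witt vectors $\W_\ell(\kk)$, which is $\mathbb Z/p^\ell\mathbb Z$ when $q=p$.

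\begin{defn}\label{def:alike}
The rings $A$ and $B$ are \emph{$n$-alike} if at least one of the following holds.
\begin{enumerate}
\item The similarity classes in $\M_n(A)$ and in $\M_n(B)$ have the same multiset of sizes.
\item The conjugacy classes in $\GL_n(A)$ and in $\GL_n(B)$ have the same multiset of sizes.
\item The group algebras $\mathbb C\GL_n(A)$ and $\mathbb C\GL_n(B)$ are isomorphic.
\end{enumerate}
\end{defn}

Onn \cite[Conjecture 1.2]{Onn} conjectured that (3) always holds. Avni, Onn, Prasad and Vaserstein \cite{AOPV} classified and counted the similarity classes for $n\le3$. They found that the number of classes depends only on $q$ and $\ell$, and offered this as evidence for the conjecture. Singla \cite[Question 4.2]{Si26} has asked whether (2) always holds. Our purpose is to show that for large $n$ all three statements fail, whatever the residue field. We prove the following.

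\begin{itemize}
\item If $\ell\ge4$, then for all large $n$ the rings $\kk[t]/(t^\ell)$ and $\W_\ell(\kk)$ are not $n$-alike (Theorem~\ref{thm:witt}).
\item If $\ell\ge4$ and $A$ and $B$ are $n$-alike for infinitely many $n$, then their quotients of length $\lfloor\ell/4\rfloor-1$ are isomorphic (Theorem~\ref{thm:ring}). So the conjecture fails for \emph{every} pair of non-isomorphic complete discrete valuation rings with residue field $\kk$.
\item If the quotients of length $\ell-1\ge1$ are isomorphic, then (1), (2) and (3) hold for all $n$ (Theorem~\ref{thm:converse}).
\end{itemize}

\medskip

Let us recall what was known. For $\ell=2$ and all $n$, Singla proved (3) in \cite{Si10} and (2) in \cite{Si26}. Similarity classes in length two are also studied by Jambor and Plesken \cite{JP}. They are listed for $n\le4$ by Prasad, Singla and Spallone \cite{PSS}, and for $n=5$ by Mukherjee, Sachdeva and Varghese \cite{MSV}.

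\smallskip

For arbitrary $\ell$, statement (3) holds when $n=2$ by \cite{Onn}. It holds when $n=3$ and $p>3$ by work of Onn, Prasad and Singla \cite{OPS}, which extends that of Avni, Klopsch, Onn and Voll \cite{AKOV}. Hadas \cite{Hadas} proved it for the standard pair when $p$ is large in terms of $n$ and $\ell$; in our results $n$ is large in terms of $q$ and $\ell$. The analogue for special linear groups is known to fail in small residue characteristic, see \cite{HS} and \cite[Remark 4.1]{Si26}. A survey is given in \cite{Sta}.

\smallskip

A classification is out of reach for large $n$, and we do not use one. We take the direct sum of \emph{all} absolutely indecomposable matrices of bounded size, with widely separated multiplicities. The order of its centralizer turns out to record the lengths of all the Hom spaces between the summands. From these lengths we read off divisibility of polynomials, then multiplicative relations between linear polynomials, and finally a quotient of the ring. Section~\ref{sec:classes} carries out the first steps for matrices, and Sections~\ref{sec:chars} and~\ref{sec:regular} do so for characters. Section~\ref{sec:ring} concludes both arguments.

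\smallskip

We do not decide the case $\ell=3$, nor the best length in Theorem~\ref{thm:ring}. We also do not decide whether the total \emph{number} of similarity classes depends only on $q$, $\ell$ and $n$.

\subsection{Some notation}

We write $\m=\pi A$ for the maximal ideal, $A_i=A/\m^i$, and use a bar for reduction modulo $\m$. The length of an $A$-module is denoted by $\len$. Until \S\ref{sec:converse} we assume that $\ell\ge4$, and we put
\[
m=\lfloor\ell/2\rfloor\ge2,\qquad m'=\ell-m .
\]
Fix an additive character $\psi$ of $A$ which is non-trivial on $\m^{\ell-1}$. The same notation is used for $B$.

A monic polynomial $f\in A[x]$ is \emph{distinguished} if $\bar f$ is a power of $x$. It is then a unit of $A((x))$, and $A[x]/(f)=A[[x]]/(f)$. It is \emph{Eisenstein} if moreover $\deg f\ge2$ and $f(0)$ generates $\m$. In that case $f(a)$ generates $\m$ for every $a\in\m$. The coefficient of $x^{-1}$ in a Laurent series is denoted by $\Res$.

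Every matrix $x\in\M_d(A)$ lies in a commutative subalgebra $S_x$ which is a direct summand of rank $d$. Indeed, write $A$ as a quotient of a discrete valuation ring $\mathcal O$ with fraction field $F$, lift $x$ to a matrix $\hat x$ which is cyclic over $F$, and reduce $F[\hat x]\cap\M_d(\mathcal O)$. We write $\zz$ for the centralizer of $\bar x$ in $\M_d(\kk)$.

\section{A simpler version: sizes of similarity classes}\label{sec:classes}

\subsection{A numerical lemma}

A \emph{piece} is a triple $(e,t,\lambda)$ consisting of two positive integers and a non-empty partition. It is \emph{split} if $t=1$. Its \emph{weight} is $t|\lambda|$, and its \emph{hooks} are the hook lengths of $\lambda$ multiplied by $t$. Let $H(e,t,\lambda)$ be the product of $q^j-1$ over the hooks $j$, and let $[n]=\prod_{j=1}^n(q^j-1)$. We write $n_1\gg\dots\gg n_r\gg1$ when each $n_i$ is sufficiently large in terms of the later ones and of the other data.

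\begin{lemma}\label{lem:decode}
Let $1\le d_1\le\dots\le d_r$ and $n_1\gg\dots\gg n_r\gg1$. Suppose that a finite family of pieces satisfies the following conditions.
\begin{enumerate}
\item[(a)] $\sum et|\lambda|\le\sum d_in_i$.
\item[(b)] $\prod H(e,t,\lambda)$ and $\prod[n_i]$ have the same valuation at every prime not dividing $[6]$.
\item[(c)] For each $i$, at most $\#\{j: d_j<d_i\}$ of the split pieces have $e<d_i$.
\end{enumerate}
Then the family consists of $r$ pieces, the $i$-th being $(d_i,1,\lambda)$ with $\lambda$ a row or a column of size $n_i$.
\end{lemma}

\begin{proof}
By Zsigmondy's theorem \cite{Zs}, for $j\ge7$ some prime divides $q^j-1$ and no $q^{j'}-1$ with $j'<j$. Descending induction on $j$ turns (b) into the statement that each $j\ge7$ occurs exactly $\#\{i:n_i\ge j\}$ times as a hook.

Put $d=d_1$ and $L=4^d+1$. By (a), at most $d$ pieces have a hook in $(n_1-L,n_1]$. By inclusion and exclusion, at least $2^{-d}L-2^d>0$ integers of this interval are prime to any $d$ given primes. So one of these pieces is split, say $(e,1,\lambda)$. We have $e\ge d$ by (c), and $e\le d$ by (a). Put $K=dL+7+\sum_{i\ge2}d_in_i$. By (a), all other pieces have weight at most $K$, and $|\lambda|\le n_1+K$. Hence $\lambda$ has exactly one hook of each length in $(K,n_1]$, and none longer. In particular, at most $K$ cells lie outside its first row and column.

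After transposing we may assume that $\lambda_1\ge n_1/2$. Since $\lambda_2\le K+1$, the first row contains the hooks $1,\dots,\lambda_1-\lambda_2$, and these include $1,\dots,3K$. The hook $K+1$ cannot occur again lower in the first column. So $\lambda_1'-\lambda_2'\le K$ and $\lambda'_1\le2K+1$, where $\lambda'$ is the transpose. Thus at most $3K$ cells lie outside the first row, and all hooks longer than $3K$ lie in that row. It therefore contains $1,\dots,n_1$, and $\lambda=(n_1)$.

Removing this piece and the index $1$ preserves the hypotheses, so we conclude by induction. When $r=0$ the family is empty by (a).
\end{proof}

\subsection{Indecomposable matrices}

View a matrix as an $A[x]$-module $V$ which is free over $A$. In case (2) of Definition~\ref{def:alike}, consider only modules on which $x$ is invertible. If $V$ is indecomposable, then $\End V$ is local. Its residue field has some degree $t$ over $\kk$, and $\rk V=et$ for an integer $e$. To each such summand, occurring with multiplicity $\mu$ in a given module, attach the piece $(e,t,(\mu))$. The automorphism group of the module is an extension of $\prod\GL_\mu(q^t)$ by a $p$-group. So the prime-to-$p$ part of its order is $\prod H(e,t,(\mu))$.

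In this section a \emph{label} is an isomorphism class of indecomposable modules with $t=1$. Put
\[
h(V,W)=\len\Hom_{A[x]}(V,W).
\]
This is symmetric, since the maps $b\mapsto bx-xb$ on $\Hom_A(V,W)$ and $\Hom_A(W,V)$ are adjoint up to sign for the trace pairing.

\begin{prop}\label{prop:labels}
Fix $D$, and let $n$ be large in terms of $q$, $\ell$ and $D$. If (1) or (2) of Definition~\ref{def:alike} holds, then there is a bijection between the labels of rank at most $D$ over $A$ and over $B$ which preserves the rank and $h$.
\end{prop}

\begin{proof}
Let $d\le D$, and suppose inductively that the two rings have equally many labels of each rank less than $d$. Interchanging them if necessary, suppose that $A$ has at least as many labels of rank $d$ as $B$. Let $V_1,\dots,V_r$ be all the labels of rank at most $d$ over $A$, with ranks $1=d_1\le\dots\le d_r$. Given $q$, $\ell$ and $D$, there are finitely many possibilities for the sequence $(d_i)$. Since $d_1=1$, we can write $n=\sum d_in_i$ with $n_1\gg\dots\gg n_r\gg1$.

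By hypothesis, some module of rank $n$ over $B$ has as many automorphisms as $V=\bigoplus V_i^{n_i}$. Its split pieces belong to distinct labels, so condition (c) of Lemma~\ref{lem:decode} holds, as do (a) and (b). The module is therefore $\bigoplus W_i^{n_i}$, where the $W_i$ are distinct labels of rank $d_i$. This completes the induction, and shows that $V_i\mapsto W_i$ is a bijection.

The $p$-part of $|\Aut V|$ is $q$ to the power
\[
\sum_{i,j}h(V_i,V_j)n_in_j-\sum_i n_i(n_i+1)/2 ,
\]
and similarly over $B$. As a polynomial in the $n_i$, this exponent belongs to a finite set which depends only on $\ell$, $D$ and $r$. Distinct members of that set take distinct values when $n_1\gg\dots\gg n_r\gg1$. Hence $h(V_i,V_j)=h(W_i,W_j)$.
\end{proof}

\subsection{Cyclic matrices}\label{sec:cyclic}

Let $\cG(A)$ be the monoid of distinguished polynomials, in which $f$ and $g$ are identified if $g/f\in1+\m^{\ell-1}x^{-1}$. It is commutative, cancellative and graded by the degree. Its elements of degree one are the classes $u_a$ of $x-a$. They are indexed by the group $X=\m/\m^{\ell-1}$, which is filtered by
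\[
X_c=\m^{\ell-c}/\m^{\ell-1}\qquad(1\le c\le\ell-1).
\]
The \emph{distance} between two elements of $X$ is the least $c$ for which they agree modulo $X_c$.

\begin{defn}\label{def:matching}
A \emph{$D$-matching} is a degree-preserving bijection $\Phi$ between the elements of degree at most $D$ in $\cG(A)$ and in $\cG(B)$, with two properties. First, $g\mid f$ if and only if $\Phi(g)\mid\Phi(f)$. Second, the bijection $\phi:X(A)\to X(B)$ defined by $\Phi(u_a)=u_{\phi(a)}$ preserves distances.
\end{defn}

\begin{prop}\label{prop:match1}
Under the hypotheses of Proposition~\ref{prop:labels} there is a $D$-matching.
\end{prop}

\begin{proof}
A label $V$ of rank $d$ is cyclic if and only if $h(V,V)=\ell d$. Indeed, $\End V$ contains $S_x+\pi^{\ell-1}\zz$, which has length $\ell d+\dim\zz-d$. The characteristic polynomial of $\bar x$ on a label is a power of an irreducible polynomial, and $h(V,W)>0$ exactly when $V$ and $W$ give the same irreducible polynomial. So the cyclic labels with residual eigenvalue $1$ are carried onto the cyclic labels with some fixed residual eigenvalue in $\kk$.

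After scalar shifts, these are the modules $A[x]/(f)$ with $f$ distinguished, and likewise for $B$. On them $h(g,f)=\len A[x]/(f,g)$. If $f$ and $g$ both have degree $d$, then they agree in $\cG(A)$ if and only if $h(g,f)\ge\ell d-1$. If $d=\deg g<\deg f$, then $g$ divides $f$ in $\cG(A)$ if and only if it does so in $A[x]$, that is, if and only if $h(g,f)=\ell d$. Finally, the distance between distinct $a,b\in X$ is $\ell-h(x-a,x-b)$.
\end{proof}

\section{Representatives for irreducible characters}\label{sec:chars}

We want to decompose characters into indecomposable constituents, as we did matrices. The orbit method is not available when $n$ is large compared with $p$, so we iterate Clifford theory in all ranks at once. The method is related to the character theory of algebra groups \cite{Halasi}, and to the reductions to automorphism groups in additive categories made by Crisp, Meir and Onn \cite{CMO}.

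\subsection{Some reductions}

Fix $n$.

\begin{defn}
A \emph{system} $(\cC,\cI,\theta)$ consists of the following.
\begin{itemize}
\item An additive $A$-linear category $\cC$ with split idempotents, together with a faithful $A$-linear functor to free $A$-modules of finite rank. Up to isomorphism $\cC$ has finitely many indecomposable objects, all of rank at most $n$. Its radical $\cJ$ is thus nilpotent.
\item An ideal $\cI\subset\cJ$, and linear characters $\theta_V$ of the groups $1+\cI(V,V)$, such that
\[
\beta(a,b):=\theta_V(1+ab)\,\theta_W(1+ba)^{-1}\qquad(a:W\to V,\ \ b:V\to W)
\]
equals $1$ whenever $a$ or $b$ lies in $\cI$. In particular $\theta_V$ is invariant under $\Aut V$.
\end{itemize}
For each $d\le n$, we require induction to be a bijection from $\bigsqcup_V\Irr(\Aut V\mid\theta_V)$ to $\Irr\GL_d(A)$, where $V$ runs over the isomorphism classes of objects of rank $d$.
\end{defn}

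The free $A$-modules form a system with $\cI=0$. The expression $\beta(a,b)$ makes sense whenever $ab$ and $ba$ lie in $\cI$. It satisfies the identities familiar from Dennis--Stein symbols \cite{DS}, each of which is immediate from the definition:
\begin{equation}\label{eq:DS}
\begin{gathered}
\beta(a,b)\beta(a,c)=\beta(a,b+(1+ba)c),\\
\beta(b,a)=\beta(a,b)^{-1},\qquad \beta(a,bc)=\beta(ab,c)\beta(ca,b).
\end{gathered}
\end{equation}
Suppose that $\beta(a,\cdot)$ is trivial on some ideal. The first identity shows that $\beta(a,b)$ depends only on $b$ modulo that ideal, and that it is additive in $b$ provided that the products $bac$ lie in the ideal.

Let $\cI'$ be an ideal with $\cI'^2\subset\cI\subset\cI'\subset\cJ$. By the last remark, $\beta$ is biadditive on $\cI'/\cI$. The group $(1+\cI'(V,V))/\ker\theta_V$ is a central extension of $(\cI'/\cI)(V,V)$, and its commutator pairing is $\beta^{\pm1}$. To see this, put $g=1+b$ and $c=(1+a)^{-1}b$ for $a,b\in\cI'(V,V)$, and compare
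\[
1+ag=(1+a)(1+ac)\qquad\text{with}\qquad g(1+ag)g^{-1}=(1+a)(1+ca).
\]

Call $\cI'$ \emph{admissible} if $\beta$ is trivial on it. In that case consider the pairs $(V,\theta'_V)$, where $\theta'_V$ is a linear character of $1+\cI'(V,V)$ extending $\theta_V$. For two such pairs, define $\beta'$ on $\cI'(W,V)\times\cC(V,W)$ by the same formula as $\beta$. Declare $b\in\cC(V,W)$ to be a morphism of pairs if $\beta'(\cdot,b)$ is trivial.

\begin{lemma}\label{lem:refine}
The pairing $\beta'$ is biadditive, and the pairs form an additive $A$-linear category with split idempotents. Let $\cC'$ consist of the pairs with no indecomposable summand of rank greater than $n$. Then $(\cC',\cI',\theta')$ is a system. An isomorphism in $\cC$ is a morphism of pairs if and only if it carries $\theta_V'$ to $\theta'_W$, and it is then invertible in $\cC'$.
\end{lemma}

\begin{proof}
The pairing $\beta'$ satisfies \eqref{eq:DS}, and is trivial on $\cI\times\cC$ and on $\cI'\times\cI'$. So it is biadditive. The morphisms of pairs include $\cI'$ and the scalars, and they are closed under composition by the last identity in \eqref{eq:DS}. The assertion about an isomorphism $b$ follows on replacing $a$ by $ab^{-1}$.

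The character $\theta_{V\oplus W}$ restricts to $\theta_V$ and $\theta_W$ on the diagonal blocks, and is trivial on the two other blocks. The group $1+\cI'(V\oplus W,V\oplus W)$ is abelian modulo $\ker\theta_{V\oplus W}$, and $\cI'/\cI$ is the direct sum of its four blocks. So $\theta_{V\oplus W}$ has an extension which restricts to $\theta'_V$, $\theta'_W$, $1$, $1$ on the four blocks. Testing $\beta'$ on one block at a time shows that the inclusions and projections are morphisms of pairs. Thus direct sums exist.

Let $\varepsilon$ be an idempotent endomorphism of $(V,\theta'_V)$. Split it in $\cC$ as $\varepsilon=ij$ with $ji=1_W$, and put $\theta'_W(1+a)=\theta'_V(1+iaj)$. Then $\beta'(a,i)=\beta'(ia,\varepsilon)=1$ and $\beta'(a,j)=\beta'(aj,\varepsilon)=1$. Thus idempotents split.

Finally, every irreducible character of $1+\cI'(V,V)$ above $\theta_V$ is linear. The isomorphism classes of pairs over $V$ are the $\Aut V$-orbits of these characters, and the automorphism groups are the stabilizers. The condition on induction is therefore the Clifford correspondence \cite[Theorem 6.11]{Isaacs}.
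\end{proof}

We call $\cC'$ a \emph{refinement} of $\cC$. A system is \emph{saturated} if $\cJ^2\subset\cI$ and $\beta$ pairs $(\cJ/\cI)(W,V)$ perfectly with $(\cJ/\cI)(V,W)$ for all $V$ and $W$.

\begin{lemma}
Every system becomes saturated after finitely many suitable refinements.
\end{lemma}

\begin{proof}
Each irreducible character $\chi$ of a group $\GL_d(A)$, $d\le n$, determines an object $V_\chi$. A refinement with $\cI'\ne\cI$ increases the bounded quantity $\sum_{\chi,\chi'}\len\cI(V_\chi,V_{\chi'})$. So we may assume that $\cI$ is the only admissible ideal.

If $\cJ^2\not\subset\cI$, take $s\ge2$ maximal with $\cJ^s\not\subset\cI$. For $a\in\cJ^s$ and $b,c\in\cJ$ we have $ab,ca\in\cI$, so $\beta(a,bc)=1$ by \eqref{eq:DS}. Then $\cI+\cJ^s$ is admissible, a contradiction. Hence $\beta$ is defined on all of $\cJ$. Its kernel is an ideal by \eqref{eq:DS}. This ideal is admissible, so it equals $\cI$.
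\end{proof}

\subsection{The first two refinements}

Start from the free modules, and refine by the ideal $\pi^{m'}\Hom_A$. The objects become free modules with an endomorphism $x$ defined modulo $\pi^m$, and
\begin{equation}\label{eq:theta}
\theta_V(1+a)=\psi(\tr(xa)).
\end{equation}
The morphisms are the maps which commute with $x$ modulo $\pi^m$.

If $\ell$ is odd we refine once more. Let $\pp(V,W)$ be the space of linear maps $\bar V\to\bar W$ which send $\ker\bar x^j$ into $\ker\bar x^j$ for all $j$, and whose image is killed by a power of $\bar x$. These spaces are closed under composition with each other and with maps commuting with $\bar x$. Also $\bar x\pp(V,V)$ consists of nilpotent maps. So $\{\pi^ma:\bar a\in\pp\}$ is an admissible ideal, on which \eqref{eq:theta} is still a character. Every extension of $\theta_V$ is obtained in this way from some choice of $x$.

For either parity, call the resulting system $(\cC_1,\cI_1,\theta)$. Its characters are given by \eqref{eq:theta}, and
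\begin{equation}\label{eq:C1}
\cC_1(V,W)=\{b:\ \tr((bx-xb)a)=0\text{ for all }a\in\cI_1(W,V)\}.
\end{equation}
Since $\cI_1\subset\pi^m\Hom_A$, this contains the module $Z(V,W)$ of maps commuting with $x$ modulo $\pi^{m'}$.

From now on $(\cC,\cI,\theta)$ is a saturated system obtained from $\cC_1$ by refinements. An object of $\cC$ has an underlying object in each intermediate system. By Lemma~\ref{lem:refine}, bijective morphisms are isomorphisms in all these systems.

\subsection{Degrees}

Let $V$ be an object of $\cC$ of rank $n$, and put $J=\cJ(V,V)$ and $I=\cI(V,V)$. Then $\Gamma=\Aut V/(1+J)$ is a product of groups $\GL_\mu(q^r)$. There is one factor for each indecomposable summand of $V$: it occurs $\mu$ times, its endomorphism ring has residue field of degree $r$, and its rank is a multiple $er$ of $r$.

By saturation, $1+J$ has a unique irreducible character above $\theta_V$, of degree $[J:I]^{1/2}$. The characters $\chi\in\Irr\GL_n(A)$ coming from $V$ therefore correspond to the irreducible projective representations $\sigma$ of $\Gamma$ with a fixed cohomology class \cite[Chapter 11]{Isaacs}. This class has $p$-power order because $1+J$ is a $p$-group. The \emph{codegree} of $\chi$ is
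\begin{equation}\label{eq:codeg}
|\GL_n(A)|/\chi(1)=(|J|\,|I|)^{1/2}\,|\Gamma|/\sigma(1).
\end{equation}

Call a factor of $\Gamma$ \emph{large} if $r\mu\ge7$. The group $\mathrm{SL}_\mu(Q)$ is perfect with trivial Schur multiplier when $Q^\mu>81$, by \cite{Steinberg}. So the abelianization and the multiplier of a large factor have order prime to $p$. Hence $\sigma$ is a tensor product of ordinary representations of the large factors with a projective representation of the product of the other factors. The latter contributes to \eqref{eq:codeg} an integer whose prime divisors divide $p\cdot[6]$.

We recall Green's description of $\Irr\GL_\mu(Q)$, see \cite{Green} and \cite[IV, (6.7)]{Mac}. Let $\omega$ run over the Frobenius orbits of multiplicative characters of the finite extensions of $\mathbb F_Q$; there are $Q-1$ orbits of size one. The irreducible characters correspond to the assignments of partitions $\lambda(\omega)$ with $\sum|\omega|\,|\lambda(\omega)|=\mu$. The prime-to-$p$ part of the codegree is the product of $Q^{|\omega|j}-1$ over all $\omega$ and all hook lengths $j$ of $\lambda(\omega)$. The $p$-part of the degree is $Q$ to the power $\sum_\omega|\omega|\sum_i(i-1)\lambda(\omega)_i$, in the convention where a row gives the trivial character.

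We attach to $\chi$ the pieces $(e,r|\omega|,\lambda(\omega))$ coming from the large factors. A \emph{label} is now a pair $(V,\omega)$, where $V$ is an isomorphism class of indecomposable objects with $r=1$, and $|\omega|=1$. The split pieces of $\chi$ belong to distinct labels. For labels with underlying objects $V$ and $W$, put
\[
h(V,W)=\len\cC(V,W)+\len\cI(W,V)-\ell\,\rk V\,\rk W .
\]
This is symmetric by saturation.

\begin{prop}\label{prop:labels2}
Fix $D$, and let $n$ be large in terms of $q$, $\ell$ and $D$. If $\mathbb C\GL_n(A)\simeq\mathbb C\GL_n(B)$, then there is a bijection between the labels of rank at most $D$ over $A$ and over $B$ which preserves the rank and $h$. It can be chosen so that some label of rank one and its image both have $\bar x=0$.
\end{prop}

\begin{proof}
We follow the proof of Proposition~\ref{prop:labels}. There are at most $q|\GL_d(A)|$ labels of rank $d$, whatever $n$ is. List the labels $(V_i,\omega_i)$ and choose the $n_i$ as in that proof, with $\bar x=0$ on $V_1$. Let $\chi$ come from $\bigoplus V_i^{n_i}$, with the row $(n_i)$ attached to the $i$-th label. Choose $\chi'\in\Irr\GL_n(B)$ of the same degree. By Lemma~\ref{lem:decode}, the pieces of $\chi'$ are rows or columns of size $n_i$, attached to distinct labels $(W_i,\omega'_i)$ of rank $d_i$. They account for the whole rank $n$, so all factors for $\chi'$ are large. As before, we obtain a bijection of labels.

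By \eqref{eq:codeg}, the square of the $p$-part of the codegree of $\chi'$ is $q$ to the power
\[
\ell n^2+\sum_{i,j}h(W_i,W_j)n_in_j-\sum_in_i-\sum_i\epsilon_i\,n_i(n_i-1),
\]
where $\epsilon_i$ is $0$ for a row and $1$ for a column. The same formula holds for $\chi$. As before, the two polynomials in the $n_i$ coincide. Their linear terms give $\epsilon_i=0$, and then their quadratic terms give $h(W_i,W_j)=h(V_i,V_j)$.

The class of the matrix $\bar x$ attached to $\chi'$ is determined by the restriction of $\chi'$ to $1+\pi^{\ell-1}\M_n(B)$. Twisting $\chi'$ by a character of the determinant keeps the degree, and adds an arbitrary scalar to $\bar x$. Since $n_1>n/2$, we may twist so that $0$ is an eigenvalue of multiplicity greater than $n/2$. For this choice of $\chi'$ we have $\bar x=0$ on $W_1$.
\end{proof}

\section{Analysis of the regular case}\label{sec:regular}

Call an object \emph{nilpotent} if $\bar x$ is nilpotent, and \emph{regular} if $\bar x$ is a single nilpotent Jordan block. The characters attached to regular objects are among those constructed in \cite{Hill,KOS,SS}. Here we need to compute $h$ on regular objects, and to show that $h$ recognizes them.

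\subsection{Regular objects}

\begin{lemma}\label{lem:C1}
Let $V=A[x]/(g)$ and $W=A[x]/(f)$, with $g$ and $f$ distinguished of degrees $d\le e$. Then $\cC_1=Z+\cI_1$ in both directions between $V$ and $W$, and
\[
\len\cC_1(V,W)+\len\cC_1(W,V)=\ell de+\ell d-2\delta,\qquad \delta=m'd-\len A_{m'}[x]/(f,g)\ge0 .
\]
\end{lemma}

\begin{proof}
In both directions $\len Z=mde+m'd-\delta$. For even $\ell$ we have $\cC_1=Z$, and the formula follows.

Let $\ell$ be odd. The annihilator of $\pp(W,V)$ is the space $\mathfrak n$ of maps sending $\ker\bar x^j$ into $\ker\bar x^{j-1}$ for all $j$. It has codimension $d$ in $\pp(V,W)$. The map $b\mapsto b\bar x-\bar xb$ sends $\pp(V,W)$ to $\mathfrak n$ with kernel of dimension $d$, so it is onto $\mathfrak n$. By \eqref{eq:C1}, $\cC_1=Z+\cI_1$, and this has length $\len Z+\dim\pp-d$. The same holds in the other direction, and $\dim\pp(V,W)+\dim\pp(W,V)=de+d$.
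\end{proof}

Let $U=1+(\pi,x)A[[x]]$. A \emph{datum} is a pair $(f,\vartheta)$, where $f$ is distinguished and $\vartheta$ is a character of $U$ which factors through $(A[x]/(f))^\times$ and satisfies
\begin{equation}\label{eq:datum}
\vartheta(1+\pi^mP)=\psi\big(\pi^m\tr(xP\mid A[x]/(f))\big)\qquad(P\in A[[x]]).
\end{equation}
The right side defines a character, because $2m+1\ge\ell$ and $\bar x$ is nilpotent. So every $f$ occurs in a datum. Data are multiplied componentwise. We call $(f,\vartheta)$ and $(g,\eta)$ \emph{equivalent} if
\begin{equation}\label{eq:equiv}
g/f\equiv1\pmod{\pi^{m'}},\qquad \frac{\vartheta(P)}{\eta(P)}=\psi\Big(\Res\Big(\Big(\frac gf-1\Big)\frac{xP'}{P}\Big)\Big)\quad(P\in U),
\end{equation}
where $P'$ is the derivative.

\begin{prop}\label{prop:data}
For $1\le d\le n$, the isomorphism classes of regular objects of rank $d$ in $\cC$ correspond to the equivalence classes of data of degree $d$. Within a class, $f$ may be replaced by any monic polynomial congruent to it modulo $\pi^{m'}$. A regular object $V$ has $\cC(V,V)=\cC_1(V,V)$, a local ring with residue field $\kk$, and $\cI(V,V)=\cJ(V,V)$.
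\end{prop}

\begin{proof}
By Nakayama's lemma $V=A[x]/(f)$, and $\cC_1(V,V)=A[x]+\cI_1(V,V)$ by Lemma~\ref{lem:C1}. In each later system, the pairings $\beta$ and $\beta'$ depend only on their arguments modulo $\cI_1$. Since $A[x]$ is commutative, they are trivial on endomorphisms of $V$. So no endomorphism is lost in a refinement, and $\cI(V,V)=\cJ(V,V)$ by saturation.

Thus $\theta_V$ is a character of $1+\cJ(V,V)$ which extends \eqref{eq:theta}. Conversely, each such extension defines an object of $\cC$, by restriction at every step. The group $1+\cJ(V,V)$ is the product of $1+\cI_1(V,V)$ and the image of $U$, and these meet in $1+\pi^mA[x]$. So the extensions correspond to the data $(f,\vartheta)$.

By Lemma~\ref{lem:C1}, $A[x]/(f)$ and $A[x]/(g)$ are isomorphic in $\cC_1$ if and only if $f\equiv g$ modulo $\pi^{m'}$. In that case the companion matrices $x_f$ and $x_g$, written in the basis $1,\dots,x^{d-1}$, define the same object of $\cC_1$. Its automorphisms fix every extension $\theta_V$. So it remains to compare $\vartheta(P)=\theta_V(P(x_f))$ with $\eta(P)=\theta_V(P(x_g))$. The map $y=x_g-x_f$ sends $x^{d-1}$ to $f-g$ and kills the other basis vectors. Terms of second order in $y$ vanish. Hence, with $Q=xP'/P$,
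\[
\eta(P)/\vartheta(P)=\psi\big(\tr(Q(x_f)y)\big)=\psi\big(\Res(Q\,(f-g)/f)\big),
\]
which is \eqref{eq:equiv}.
\end{proof}

Condition \eqref{eq:equiv} involves only the ratios $g/f$ and $\eta/\vartheta$. The classes of data therefore form a commutative cancellative graded monoid, which does not depend on $n$. When dealing with characters, we denote this monoid by $\cG(A)$.

Its elements of degree one are indexed by the character group $X$ of $(1+\m)/(1+\m^{\ell-1})$. For $\nu\in X$ there is $a\in\m$, unique modulo $\pi^{m'}$, with $\nu(1+y)=\psi(ay)$ for $y\in\m^m$. We call $a$ a \emph{parameter} of $\nu$. The corresponding element is
\[
u_\nu=\big(x-a,\ P\mapsto\nu(P(a))\big).
\]
Let $X_c$ consist of the characters which are trivial on $1+\m^c$. For $c\ge m$ this means that $a\in\m^{\ell-c}$. Distances and $D$-matchings are defined as in \S\ref{sec:cyclic}.

\begin{prop}\label{prop:h}
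Let $V$ and $W$ be regular objects of ranks $d\le e$.
\begin{enumerate}
\item[(a)] If $d=e$, then $h(V,W)\le\ell d-1$, with equality if and only if $V\simeq W$.
\item[(b)] If $d<e$, then $h(V,W)=\ell d$ if and only if $V$ divides $W$ in $\cG(A)$. In that case $\cI=\cC_1$ in both directions between $V$ and $W$.
\item[(c)] If $V=u_\nu$ and $W=u_{\nu'}$, where $\nu\ne\nu'$ have distance $c$, then $h(V,W)=\ell-c$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:C1},
\[
h(V,W)=\ell d-2\delta-\len(\cC_1/\cC)(V,W)-\len(\cC_1/\cI)(W,V).
\]

(a) If $V\simeq W$, this equals $\ell d-1$ by Proposition~\ref{prop:data}. Suppose that $V\not\simeq W$ and $\delta=0$. Then $\cC_1$ contains bijections in both directions and $\cC$ contains none, so both lengths are positive.

(b) Let $V=(g,\eta)$ and $W=(f,\vartheta)$. If $h(V,W)=\ell d$, then $\delta=0$, so we may assume that $f=gw$. Moreover, the projection $a:W\to V$ lies in $\cI$, and for each polynomial $P$ the map $b:V\to W$ of multiplication by $wP$ lies in $\cC$. The equation $\beta(a,b)=1$ reads $\eta(1+wP)=\vartheta(1+wP)$. So $(w,\vartheta/\eta)$ is a datum, and $V$ divides $W$.

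Conversely, suppose that $f=gw$ and that $(w,\vartheta/\eta)$ is a datum. The characters $\theta_V$ and $\theta_W$ define $\beta$ on all of $\cC_1(W,V)\times\cC_1(V,W)$. By \eqref{eq:DS} it depends only on its arguments modulo $\cI_1$. Modulo $\cI_1$ all these maps are $A[x]$-linear, and on $A[x]$-linear maps $\beta$ is trivial by the computation just made. So no morphism is lost in a refinement, and $\cI=\cC_1$ by saturation. Hence $h(V,W)=\ell d$.

(c) Write $\cI(W,V)=\m^i$ and $\cC(V,W)=\m^j$. Induction on the refinements shows that $j=\max(0,c-i)$. Since $V\not\simeq W$ we have $j>0$. So $h(V,W)=\ell-i-j=\ell-c$.
\end{proof}

\subsection{Sieving away the other objects}

\begin{lemma}\label{lem:sieve}
Let $V$ and $W$ be the objects underlying two labels, with $\rk V=d$.
\begin{enumerate}
\item[(a)] If $V$ is nilpotent and $W$ is not, then $h(V,W)=0$.
\item[(b)] If $V$ is nilpotent but not regular, then $h(V,V)\ge\ell d$.
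\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose first that $\bar x$ is invertible on $W$. Then $b\mapsto bx-xb$ is bijective in both directions, and \eqref{eq:C1} gives
\[
\cC_1(V,W)=\cI_1(V,W)=\pi^{m'}\Hom_A(V,W),\qquad \cC_1(W,V)=\cI_1(W,V)=\pi^{m}\Hom_A(W,V).
\]
These modules are unchanged by refinement, so $h(V,W)=0$. In general, let $\varepsilon\in A[x]$ be the idempotent projecting $W$ onto its nilpotent part. By the same computation, each element of $\cC_1(W,W)$ is congruent modulo $\cI_1$ to one which commutes with $\varepsilon$. So $\varepsilon$ survives every refinement. As $W$ is indecomposable and not nilpotent, $\varepsilon=0$.

\smallskip

(b) Let $E$ and $F$ be $A$-submodules of $\cC_1(V,V)$ with the following property.
\begin{quote}
$(*)$\ \ If $a\in E$, $b\in F$ and $ab$ is nilpotent, then $(1+ba)^{-1}(1+ab)$ lies in $1+\cI_1(V,V)$ and in the kernel of \eqref{eq:theta}.
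\end{quote}
In any of the systems from $\cC_1$ to $\cC$, let $R$ be the endomorphism ring of $V$ and $I$ the given ideal in it. Put
\[
\Lambda=\len(E\cap R+I)+\len(F\cap R+I).
\]
Consider a refinement from $(R,I)$ to $(R',I')$. By $(*)$, the pairing $\beta'$ embeds $(E\cap R)/(E\cap R')$ in the character group of $I'/(F\cap I'+I)$. The same holds with $E$ and $F$ interchanged. Adding the two resulting inequalities shows that $\Lambda$ does not decrease. In $\cC$, let $J=\cJ(V,V)$. Then $R/J=\kk$, and the images of $E\cap J$ and $F\cap J$ in $J/I$ are orthogonal for a perfect pairing. So in $\cC$
\[
\Lambda\le2+\len J+\len I=h(V,V)+\ell d^2+1 .
\]
It thus suffices to find $E$ and $F$ with $\Lambda>\ell d^2+\ell d$ in $\cC_1$. Let $\lambda$ be the Jordan type of $\bar x$. Then $\lambda_1<d$, and $\dim\zz=\sum(2i-1)\lambda_i\ge d+2(d-\lambda_1)$.

\textbf{Case $\ell$ odd.} Take $E=F=S_x$. Since $2\dim\pp(V,V)=d^2+\dim\zz$, we have
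\[
\Lambda\ge2\big(md+md^2+\dim\pp(V,V)\big)>\ell d^2+\ell d .
\]

\textbf{Case $\ell$ even.} Take $E=A[x]+\pi S_x$ and $F=S_x+\{\pi^{m-1}z:\bar z\in\zz\}$. Then
\[
\Lambda=2md^2+(md-d+\lambda_1)+(md+\dim\zz-d)>\ell d^2+\ell d .
\]
To check $(*)$, write $b=s+(1+as)\zeta$, with $s\in S_x$, $\zeta=\pi^{m-1}z$ and $\bar z\in\zz$. This is possible because $1+as\equiv1+ab$ modulo $\pi$, so that $1+as$ is invertible. As $\bar a\in\kk[\bar x]$, the commutator $[a,\zeta]$ is divisible by $\pi^m$. Using $3m-2\ge\ell$, we get
\[
(1+ba)^{-1}(1+ab)=(1+\zeta a)^{-1}(1+a\zeta)=1+[a,\zeta]-\zeta a[a,\zeta].
\]
Now $\tr(x[a,\zeta])=0$, since $x$ commutes with $a$. It remains to show that $\tr(w[a,z])\in\m^2$ for $w=xza$. The centralizer of a nilpotent Jordan matrix has a basis defined over $\mathbb Z$. So we can write $a=a_0+\pi a_1$ and $z=z_0+\pi z_1$ with $[a_0,z_0]=0$. Modulo $\pi^2$, the trace is then $\pi\tr(w[a_1,z_0]+w[a_0,z_1])$. This lies in $\m^2$, because $\bar w$ commutes with $\bar z$ and $\bar a$.
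\end{proof}

\begin{prop}\label{prop:match2}
Fix $D$, and let $n$ be large in terms of $q$, $\ell$ and $D$. If $\mathbb C\GL_n(A)\simeq\mathbb C\GL_n(B)$, then there is a $D$-matching.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:labels2} with $D+1$, and let $V_1$ be the object of rank one singled out there. Let $V$ be regular of rank at most $D$, and let $W$ be the product $VV_1$ in $\cG(A)$. Then $h(V,W)$ and $h(V_1,W)$ are positive by Proposition~\ref{prop:h}(b). By Lemma~\ref{lem:sieve}(a), the image of any label over $V$ is nilpotent. By Lemma~\ref{lem:sieve}(b) and Proposition~\ref{prop:h}(a), it is regular. The same applies to the inverse bijection. By Proposition~\ref{prop:h}(a), the bijection descends from labels to regular objects. Parts (b) and (c) show that it is a $D$-matching.
\end{proof}

\section{Recovering the ring}\label{sec:ring}

In \S\ref{sec:products} and \S\ref{sec:main}, $\cG(A)$ is either the monoid of Section~\ref{sec:classes} or that of Section~\ref{sec:regular}. Arguments common to the two cases are written with $X$ multiplicative. An element of $\cG(A)$ is \emph{Eisenstein} if it has a representative whose polynomial is Eisenstein.

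\subsection{From divisibility to products}\label{sec:products}

\begin{lemma}\label{lem:eis}
\begin{enumerate}
\item[(a)] If $v$ is Eisenstein and $u_\nu$ divides $vu_{\nu'}$, then $\nu=\nu'$.
\item[(b)] The Eisenstein elements generate the group of fractions of $\cG(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $f$, $x-a$ and $x-a'$ be the polynomials of $v$, $u_\nu$ and $u_{\nu'}$. For the first monoid we have $f(a)(a-a')=0$, so $a-a'\in\m^{\ell-1}$.

For the second, write $W=vu_{\nu'}=v_1u_\nu$, and realize $W$ on $A[x]/((x-a')f)$ in a system with $n>\deg f$. The polynomial $f_1$ of $v_1$ satisfies $(x-a)f_1\equiv(x-a')f$ modulo $\pi^{m'}$. Comparing coefficients of $x$ shows that $f_1$ is Eisenstein. Consider the maps $u_{\nu'}\to W$ and $u_\nu\to W$ sending $1$ to $f$ and to $f_1$. Consider also the maps $W\to u_\nu$ and $W\to u_{\nu'}$ which evaluate a polynomial of degree at most $\deg f$ at $a$ and at $a'$. All four commute with $x$ modulo $\pi^{m'}$, so they lie in $\cI$ by Proposition~\ref{prop:h}(b).

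The composites $u_{\nu'}\to u_\nu$ and $u_\nu\to u_{\nu'}$ are $f(a)$ and $f_1(a')$, and both generate $\m$. Since $\beta$ is trivial on $\cI$, we get $\nu=\nu'$ on $1+\m^2$. As $m\ge2$, we may now take $a'=a$. Pairing the map $u_\nu\to W$, $1\mapsto cf$, with the evaluation at $a$ gives
\[
\nu(1+cf(a))=\theta_W(1+cf)=\nu'(1+cf(a))\qquad(c\in A).
\]
So $\nu=\nu'$.

(b) For $c\in\m$ and $e>i\ge1$, the ratio of the Eisenstein polynomials $x^e-\pi+cx^{e-i}$ and $x^e-\pi$ is congruent to $1+cx^{-i}$ modulo $c\m$. These ratios generate $1+x^{-1}\m[x^{-1}]$, by successive approximation. There are Eisenstein polynomials of degrees $2$ and $3$, so every distinguished polynomial lies in the group generated by the Eisenstein ones. This settles the first monoid.

For the second, it remains to obtain the fractions $(1,\vartheta)$. By \eqref{eq:datum}, such a $\vartheta$ is a continuous character of the profinite group $U/(1+\pi^mA[[x]])$. If it factors through $A_m[x]/(x^e-\pi)$ for some $e\ge2$, it is a ratio of two Eisenstein data. Characters of this kind separate points. Indeed, $A_m[x]/(x^e-\pi)$ is a local principal ideal ring of length $me$ with uniformizer $x$. If $j<m$ and $\bar P$ has order $i<e$ in $x$, then $\pi^jP$ has valuation $je+i<me$ in this ring. By Pontryagin duality, these characters generate all continuous characters.
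\end{proof}

\begin{prop}\label{prop:relations}
For every $L$ there is a $D$, depending only on $A$ and $L$, such that every $D$-matching has the following property. If $r\le L$ and $\prod_{i=1}^ru_{\nu_i}=\prod_{i=1}^ru_{\nu'_i}$ in $\cG(A)$, then $\prod_{i=1}^r u_{\phi(\nu_i)}=\prod_{i=1}^r u_{\phi(\nu'_i)}$ in $\cG(B)$.
\end{prop}

\begin{proof}
For $u$ of degree one put $\partial_u(g)=\Phi(gu)/\Phi(g)$, an element of $\cG(B)$ of degree one. Let $v$ be Eisenstein, with $\deg(guv)\le D$. By cancellation and Lemma~\ref{lem:eis}(a), $guv$ is the only common multiple of $gu$ and $gv$ of its degree. So $\Phi(guv)$ is the only common multiple of $\Phi(gu)$ and $\Phi(gv)$ of that degree. But $\Phi(gv)\,\partial_u(g)$ is such a common multiple. Hence $\partial_u(gv)=\partial_u(g)$.

By Lemma~\ref{lem:eis}(b), each of the finitely many $g$ of degree at most $L$ satisfies an equation $gv_1\cdots v_j=v'_1\cdots v'_{j'}$ with Eisenstein factors. Take $D$ greater than the degrees of all these products. Then $\partial_u(g)=\partial_u(1)=\Phi(u)$ for all such $g$. By induction, $\Phi(\prod u_{\nu_i})=\prod u_{\phi(\nu_i)}$ for products of at most $L$ factors.
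\end{proof}

Propositions~\ref{prop:match1}, \ref{prop:match2} and \ref{prop:relations} now give the following, for one of the two monoids.

\begin{quote}
$(**)$\ \ \emph{If $A$ and $B$ are $n$-alike for a single $n$ which is large in terms of $A$ and $L$, then there is a distance-preserving bijection $\phi:X(A)\to X(B)$ which preserves all relations between products of at most $L$ elements of degree one.}
\end{quote}

\subsection{The main theorems}\label{sec:main}

\begin{theorem}\label{thm:witt}
Let $\kk$ be any finite field and let $\ell\ge4$. Put $A=\kk[t]/(t^\ell)$ and $B=\W_\ell(\kk)$. For all sufficiently large $n$,
\[
\mathbb C\GL_n(A)\not\simeq\mathbb C\GL_n(B).
\]
Moreover, the multisets of class sizes of $\GL_n(A)$ and $\GL_n(B)$ are different, and so are those of $\M_n(A)$ and $\M_n(B)$.
\end{theorem}

\begin{proof}
Put $N=p^{\ell-3}$. Then $2N\ge\ell$, so $(x^2-t^2)^N=x^{2N}$ over $A$. Suppose that the rings are $n$-alike for a large $n$, and apply $(**)$ with $L=2N$.

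\textbf{Class sizes.} We have $(u_tu_{-t})^N=u_0^{2N}$. Represent $\phi(0)$, $\phi(t)$ and $\phi(-t)$ by $b$, $b+y$ and $b+z$. Since $\phi$ preserves distances, $y$ and $z$ both generate $pB$. After the shift $x\mapsto x+b$, the relation over $B$ says that
\[
\big((x-y)(x-z)\big)^N\in x^{2N}+p^{\ell-1}Bx^{2N-1}.
\]
The coefficient of $x^{2N-1}$ gives $y+z\in p^2B$. The coefficient of $x^{2N-2}$ is then $\binom N2(y+z)^2+Nyz=Nyz\ne0$, a contradiction.

\textbf{Characters.} Choose $\nu\in X(A)$ with parameter $t$, so that $\nu^{-1}$ has parameter $-t$. The datum $(u_\nu u_{\nu^{-1}})^N$ has polynomial $x^{2N}$ and character $P\mapsto\nu(P(t)^N/P(-t)^N)$. This character is trivial. For $p=2$ this is clear, and for odd $p$ it follows from $N\ge\ell-1$. Thus $(u_\nu u_{\nu^{-1}})^N=u_1^{2N}$, and therefore
\begin{equation}\label{eq:rel}
(u_{\nu_+}u_{\nu_-})^N=u_{\nu_0}^{2N}\quad\text{in }\cG(B),\qquad\text{where }\nu_\pm=\phi(\nu^{\pm1}),\ \ \nu_0=\phi(1).
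\end{equation}

Let $b$, $b+y$ and $b+z$ be parameters of $\nu_0$, $\nu_+$ and $\nu_-$. Again $y$ and $z$ both generate $pB$, and we claim that $y+z\in p^2B$. For odd $p$, evaluating \eqref{eq:rel} on constant series shows that $\nu_+\nu_-\nu_0^{-2}$ is trivial on the $N$-th powers in $1+pB$. These form $1+p^{\ell-2}B$, which gives the claim. For $p=2$, the characters $\nu$ and $\nu^{-1}$ have a common parameter. So $y\equiv z$ modulo $4$, and the claim follows again.

Let $\xi\in X(B)$ have parameter $c$. Then $(1-c/x)^N\equiv1$ modulo $p^{\ell-2}$, and $\ell-2\ge m'$. So $u_\xi^N$ is represented by a unique datum of the form $(x^N,\vartheta)$. Fix $w\in B$ and take $P=1+wx$. Since $(1+wc)^N\in1+p^mB$, formula \eqref{eq:equiv} gives $\vartheta(P)=\psi(F(c))$, where
\[
F(c)=c\big((1+wc)^N-1\big)+\sum_{j\ge2}\binom Njw^{j-1}c^j=\sum_{j\ge2}\binom{N+1}jw^{j-1}c^j .
\]
Hence \eqref{eq:rel} implies that $\psi(\Delta)=1$, where $\Delta=F(b+y)+F(b+z)-2F(b)$. Expanding at $b$ gives
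\[
\Delta=(N+1)\big((1+wb)^N-1\big)(y+z)+\sum_{j\ge2}\binom{N+1}jw^{j-1}(1+wb)^{N+1-j}(y^j+z^j).
\]

The first term lies in $p^{\ell-2}\cdot p^2B=0$. The binomial coefficient has valuation at least $\ell-3-v_p(j(j-1))$. The element $y^j+z^j$ has valuation at least $j$, and at least $j+1$ if $j$ is odd or $p=2$. For $j\ge3$ these bounds add up to at least $\ell$. One checks this directly for $j=3$ and $j=4$, and for $j\ge5$ it follows from $v_p(j(j-1))\le\lfloor\log_2j\rfloor\le j-3$. For $j=2$ we use $y^2+z^2=(y+z)^2-2yz$, and find that
\[
\Delta=-Nyzw .
\]
As $w$ varies, this runs over $p^{\ell-1}B$, where $\psi$ is non-trivial. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:ring}
Let $\ell\ge4$ and $s=\lfloor\ell/4\rfloor$. If $A$ and $B$ are $n$-alike for one sufficiently large $n$, then $A_{s-1}\simeq B_{s-1}$ as rings.
\end{theorem}

\begin{proof}
We may assume that $s\ge2$. Define surjective homomorphisms
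\[
\alpha:X_{\ell-s}\to A_s,\qquad\kappa:X_{2s}\to A_s
\]
as follows. If $u_\nu$ has polynomial $x-a$, then $\alpha(\nu)=a/\pi^s$. For the first monoid, $\kappa(\gamma)=\gamma/\pi^{\ell-2s}$. For the second, $\kappa(\gamma)$ is defined by $\gamma(1+\pi^sy)=\psi(\pi^{\ell-s}\kappa(\gamma)y)$. In both cases $\ker\kappa=X_s$, and $\alpha(\nu)$ is a non-unit exactly when $\nu\in X_{\ell-s-1}$.

We claim that for $\nu_0\in X$, $\nu_i\in X_{\ell-s}$ and $\gamma_i\in X_{2s}$,
\begin{equation}\label{eq:linear}
\prod_iu_{\nu_0\nu_i\gamma_i}=\prod_iu_{\nu_0\nu_i}\quad\Longleftrightarrow\quad\prod_i\gamma_i=1\ \text{ and }\ \sum_i\kappa(\gamma_i)\alpha(\nu_i)=0 .
\end{equation}
Let $x-a_0$ and $x-a_i$ be polynomials of $u_{\nu_0}$ and $u_{\nu_i}$, so that $a_i\in\m^s$. For the first monoid, lift the $\gamma_i$ to $\m^{\ell-2s}$. The ratio of the two products is then
\[
1-\frac{\sum\gamma_i}{x-a_0}-\frac{\sum\gamma_ia_i}{(x-a_0)^2}.
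\]
For the second monoid the two polynomials agree, because $2s\le m$. The ratio of the characters is
\[
P\longmapsto\prod_i\gamma_i\big(P(a_0)\big)\,\gamma_i\big(1+a_iP'(a_0)/P(a_0)\big).
\]
Here $P(a_0)\in1+\m$ and $P'(a_0)\in A$ can be chosen independently. This proves \eqref{eq:linear} in both cases.

Take $\phi$ from $(**)$. For $(\nu,\gamma)\in X_{\ell-s}\times X_{2s}$, put $\nu^*=\phi(\nu)/\phi(1)$ and $\gamma^*=\phi(\nu\gamma)/\phi(\nu)$. Since $\phi$ preserves distances, $\nu\mapsto\nu^*$ is a bijection onto $X_{\ell-s}(B)$. For fixed $\nu$, the map $\gamma\mapsto\gamma^*$ is a bijection onto $X_{2s}(B)$. Both bijections respect the filtrations. We assert that
\[
T:\ \kappa(\gamma)\,(1,\alpha(\nu))\longmapsto\kappa(\gamma^*)\,(1,\alpha(\nu^*))
\]
extends to an additive map $A_s^2\to B_s^2$.

Suppose that a sum of vectors $\kappa(\gamma_i)(1,\alpha(\nu_i))$ vanishes. Then $\gamma=\prod\gamma_i$ lies in $X_s$. Append the pair $(1,\gamma^{-1})$, whose vector and proposed image are both zero. By \eqref{eq:linear} we obtain a relation in $\cG(A)$, which $\phi$ preserves if $L$ is large enough. By \eqref{eq:linear} for $B$, with $\nu_0=\phi(1)$, the sum of the proposed images vanishes. The finite group $A_s^2$ is presented by finitely many such sums, so one value of $L$ suffices. This proves the assertion.

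The map $T$ sends the line $A_s(1,\alpha(\nu))$ onto the line $B_s(1,\alpha(\nu^*))$. In particular, it sends $A_s(1,0)$ onto $B_s(1,0)$, and $A_s(1,1)$ onto $B_s(1,\epsilon)$ for some unit $\epsilon$. Use the bases $(1,0),(1,1)$ and $(1,0),(1,\epsilon)$. Then $T=T_1\oplus T_2$, with additive bijections $T_1,T_2:A_s\to B_s$. In these bases, the lines with $\alpha(\nu)$ a non-unit are exactly the graphs of multiplication by non-units, and likewise over $B$. So there is a bijection $\rho$ between the maximal ideals of $A_s$ and $B_s$ such that
\[
T_2(yz)=\rho(y)\,T_1(z)\qquad(y\in\m A_s,\ z\in A_s).
\]
Taking $z=1$ shows that $T_1(1)$ is a unit, because $T_2$ is injective. Hence $T_2$ restricts to an additive bijection of the maximal ideals, and $T_2(yz)=T_2(y)\,T_1(z)/T_1(1)$. Conjugation by $T_2$ therefore identifies the image of $A_s$ in $\End_{\mathbb Z}(\m A_s)$ with the corresponding image of $B_s$. These rings are $A_{s-1}$ and $B_{s-1}$.
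\end{proof}

\begin{cor}
Let $\mathcal O$ and $\mathcal O'$ be complete discrete valuation rings with the same finite residue field. Their quotients of length $\ell$ are $n$-alike for all $\ell$ and $n$ if and only if $\mathcal O\simeq\mathcal O'$.
\end{cor}

\begin{proof}
If the quotients are always alike, then by Theorem~\ref{thm:ring} the isomorphisms between the quotients of length $s$ form an inverse system of non-empty finite sets. Its limit is non-empty. The converse is clear.
\end{proof}

\subsection{A converse}\label{sec:converse}

The conclusion of Theorem~\ref{thm:ring} cannot be strengthened to $A\simeq B$. The following result extends the length two theorems of \cite{Si10,JP,Si26}, and uses their lifting arguments.

\begin{theorem}\label{thm:converse}
If $\ell\ge2$ and $A_{\ell-1}\simeq B_{\ell-1}$, then all three statements of Definition~\ref{def:alike} hold for every $n$.
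\end{theorem}

\begin{proof}
Let $\W$ be the ring of Witt vectors of $\kk$, and put $\W_2=\W/p^2\W$. Choose uniformizers of $A$ and $B$ with the same image in the common quotient. Then there are $g\in t\W[t]$ and $c\in\W$ with
\[
A=\W[t]/(t^\ell,\,p-g),\qquad B=\W[t]/(t^\ell,\,p-g-ct^{\ell-1}).
\]
The fibre product $E=A\times_\kk\W_2$ equals $\W[t]/(t^\ell,\,t(p-g),\,p(p-g))$. So $B$ is the quotient of $E$ by the ideal of length one generated by $(-c\pi^{\ell-1},p)$.

Let $\bar x\in\M_n(\kk)$. Lift its invariant factors to monic polynomials over $\W_2$, each dividing the next. This gives a lift $\tilde x$ whose centralizer maps onto that of $\bar x$. Sending $x$ to the image of $(x,\tilde x)$ is a bijection from the lifts of $\bar x$ over $A$ to those over $B$. Likewise, every element of $\GL_n(B)$ whose reduction commutes with $\bar x$ is the image of a pair $(y,\tilde y)$ with $\tilde y$ commuting with $\tilde x$. Conjugation by this pair sends $(x,\tilde x)$ to $(yxy^{-1},\tilde x)$. So the bijection respects similarity in both directions, which proves (1) and (2).

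The normal subgroup $1+\M_n(\m^{\ell-1}\times p\W_2)$ of $\GL_n(E)$ is isomorphic to $\M_n(\kk)^2$. Identify its characters with pairs of matrices by the trace form. The irreducible characters of $\GL_n(A)$ are those of $\GL_n(E)$ lying above a pair $(\bar x,0)$. The irreducible characters of $\GL_n(B)$ are those lying above a pair $(\bar x,\bar c\bar x)$. These two pairs have the same stabilizer. By \cite{Si10}, every character of $1+p\M_n(\W_2)$ extends to its stabilizer in $\GL_n(\W_2)$. So $(0,\bar c\bar x)$ extends to a linear character of the common stabilizer. Tensoring with this extension and inducing gives a degree-preserving bijection, which proves (3).
\end{proof}

\end{document}
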